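\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbf C}}
\newcommand{\RR}{{\mathbf R}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ann}{\mathrm{ann}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}

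\title[Uniform linearity of 3-manifold groups]{Uniform linearity of $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57M05; Secondary 57K32, 20H20}

\begin{document}

\begin{abstract}
We prove that there is one integer $n$ such that the fundamental group of every $3$-manifold embeds into $\GL(n,\CC)$. Thus Thurston's question on faithful representations of $3$-manifold groups has a positive answer once his dimension four is replaced by a larger constant.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the size of the matrices needed to represent a $3$-manifold group faithfully. We show that the size can be chosen independently of the manifold.

\begin{theorem}\label{main}
There is an integer $n$ such that the fundamental group of every connected $3$-manifold is isomorphic to a subgroup of $\GL(n,\CC)$. One may take $n=331778$.
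\end{theorem}

The manifold need not be compact or orientable, and its group need not be finitely generated. We have not tried to make $n$ small, and the representations are not claimed to be discrete. Unlike linearity with no bound on the degree, the conclusion passes to limits:

\begin{cor}\label{limits}
Suppose that every finite subset of a countable group $G$ is mapped injectively by some homomorphism from $G$ to a $3$-manifold group. Then $G$ embeds into $\GL(n,\CC)$.
\end{cor}

By the Hilbert basis theorem, Theorem \ref{main} also implies that $3$-manifold groups form an equationally Noetherian family. Groves, Hull and Liang proved this by other methods \cite{GHL}.

William Thurston asked whether every finitely generated $3$-manifold group embeds into $\GL(4,\RR)$ \cite[Problem 3.33]{Ki}. Jack Button found graph manifolds for which this fails \cite{Bu}. That left two questions: whether the groups are linear at all, and whether some other fixed dimension works (cf.~\cite[Question 7.3.1]{AFW}, \cite[Problem 3.37]{BKR}).

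The first question has been settled. Yi Liu showed that the group of a nonpositively curved graph manifold virtually embeds into a right-angled Artin group, and so is linear \cite{Li}. Piotr Przytycki and Daniel Wise did the same for graph manifolds with boundary and for mixed manifolds \cite{PW1,PW2}; the latter result rests on the work of Ian Agol and of Wise \cite{Ag,Wi1}. The remaining closed graph manifolds were treated recently by Wise \cite{Wi2} and by Xiaolei Wu and Shengkui Ye \cite{WY}. These results do not answer the second question. For a mixed manifold, the representation is induced from a special finite cover, and neither the degree of that cover nor the rank of the Artin group is bounded. Our proof makes no use of cube complexes, and passes to a double cover at most twice.

Here is the plan. In the main case the manifold is cut along tori into hyperbolic and Seifert fibered pieces. A standard bending argument takes care of faithfulness, once there is a representation of bounded degree that detects the geometry of every piece. The difficulty is to produce such a representation. The geometric representations on the two sides of a torus do not agree there, and a general hyperbolic piece offers little else to work with.

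We start from the sum of the $9$-dimensional and the $3$-dimensional symmetric powers of the geometric representation, and deform it over $\CC[\eps]/(\eps^{12})$. A unipotent representation of a torus group is a module over $\CC[x,y]$. We write down an explicit graded module in which $x$ plays the role of $\eps$ for one side and $y$ plays it for the other. The deformation needed to realize this module could be obstructed by closed surfaces inside a hyperbolic piece. The numbers above are chosen so that the only such obstruction is the square of a $1$-form under a symmetric pairing, which vanishes. The resulting peripheral modules differ from the graded one by terms of higher degree, and we match these one degree at a time. Certain Seifert fibered pieces resist this scheme because of their charge. They are filled in afterwards, in the adjoint representation, using parabolic cohomology of the base orbifold.

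The tools we borrow are the cohomology computation of Pere Menal-Ferrer and Joan Porti \cite{MP1,MP2}, the order-by-order solution of the Maurer--Cartan equation (cf.~\cite{GM}), and the transverse slices of Kostant and Slodowy \cite{Sl}. Bending by a generic parameter goes back at least to Peter Shalen \cite{Sh}; a related degree argument appears in \cite{Wi3}.

Section \ref{Sec-prelim} fixes notation and collects these tools. Section \ref{Sec-pieces} constructs representations of a single piece, and Section \ref{Sec-matching} matches them along the tori. Section \ref{Sec-exceptional} treats the exceptional pieces. Theorem \ref{main} is proved in Section \ref{Sec-mainProof}.

\section{Preliminaries}\label{Sec-prelim}

Standard facts about $3$-manifolds can be found in \cite{AFW}. Until Section \ref{Sec-mainProof}, $M$ is a closed oriented irreducible $3$-manifold with the following property:
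\begin{itemize}
\item[$(*)$] the JSJ decomposition has at least one torus, and every piece is either hyperbolic or Seifert fibered over an orientable hyperbolic orbifold.
\end{itemize}

\subsection{Pieces and their boundary tori}\label{Subsec-pieces}

Write $J_v$ for the piece at a vertex $v$ of the JSJ graph, and $\Gamma_v=\pi_1(J_v)$. The boundary tori $T_\delta$ of the pieces are indexed by the ends $\delta$ of edges. The opposite end is $\bar\delta$, and we identify $T_\delta$ with $T_{\bar\delta}$.

Fix a \emph{geometric representation} $\Gamma_v\to\PSL(2,\CC)$. For a hyperbolic piece it is the holonomy compatible with the orientation. For a Seifert fibered piece it is the holonomy of a complete finite-area hyperbolic structure on the base orbifold $O_v$. Let $\se\in\mathfrak{sl}_2$ be the standard raising operator. After a conjugation depending on $\delta$, an element $\tau\in\pi_1(T_\delta)$ acts as $\exp(z_\delta(\tau)\se)$ for a nonzero class $z_\delta\in H^1(T_\delta;\CC)$. In the Seifert case $z_\delta$ kills the fiber, and we normalize it to have period $1$ on the oriented boundary circle of $O_v$.

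We shall also choose a class $\chi_v\in H^1(J_v;\CC)$, with restrictions $\chi_\delta$ to the tori. For a hyperbolic piece, it is real and nonzero on every boundary torus. Such a class exists because each boundary torus has nonzero image in $H_1(J_v;\RR)$. For a Seifert fibered piece, $\chi_v$ takes the value $1$ on the regular fiber. In both cases $(z_\delta,\chi_\delta)$ is a basis of $H^1(T_\delta;\CC)$. Let
$$(u_\delta,\,x_\delta)$$
be the dual basis of $H_1(T_\delta;\CC)$. In the Seifert case, $x_\delta$ is the fiber.

The real points divide the projective line of $H_1(T_\delta;\CC)$ into two closed discs. The boundary orientation of $T_\delta$ singles out one of them, $\mathbf D_\delta$, and then $\mathbf D_{\bar\delta}$ is the other. We choose the convention so that $[x_\delta]$ is interior to $\mathbf D_\delta$ for every hyperbolic piece. Since adjacent Seifert fibered pieces have different fibers, $x_\delta$ and $x_{\bar\delta}$ are always linearly independent.

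By taking logarithms, we regard a unipotent representation of $\pi_1(T_\delta)$ as an action of $H_1(T_\delta;\CC)$ by commuting nilpotent operators. The associated flat bundle has a frame in which the connection form is the constant $1$-form given by this action.

\subsection{Twisted cohomology}

Let $S_j$ be the irreducible representation of $\PSL(2,\CC)$ of dimension $2j+1$. We call $j$ its \emph{spin}. Its \emph{weights} are $-j,\dots,j$, and $\se$ raises weight by one. We view $S_j$ as a flat bundle on $J_v$ or $O_v$, framed on the boundary so that the connection form is $z_\delta\se$.

\begin{theorem}[Menal-Ferrer--Porti]\label{Thm-MP}
Let $J_v$ be hyperbolic and $j\ge1$. Choose a nontrivial $\gamma_\delta\in\pi_1(T_\delta)$ for each boundary torus. Then the restriction
$H^1(J_v;S_j)\to\bigoplus_\delta H^1(\langle\gamma_\delta\rangle;S_j)$
is an isomorphism.
\end{theorem}

The two sides have the same dimension by \cite{MP1}. Injectivity is the infinitesimal form of the main theorem of \cite{MP2}, applied to a summand of $\mathfrak{sl}_m=S_1\oplus\dots\oplus S_{m-1}$.

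\begin{lemma}\label{solve}
Let $J_v$ be hyperbolic and $j\ge1$. Let $\beta$ be a closed $S_j$-valued $2$-form whose restriction to each $T_\delta$ is $(z_\delta\wedge\chi_\delta)\,b_\delta$ with $b_\delta\in\se S_j$ constant. Given $X_\delta\in S_j$, there is a $1$-form $\omega$ with $\ud\omega=-\beta$ whose restriction to each $T_\delta$ is $z_\delta X_\delta+\chi_\delta Y_\delta$, for some constant $Y_\delta$.
\end{lemma}

\begin{proof}
Constant forms compute the cohomology of a torus with unipotent coefficients, and $\ud(zX+\chi Y)=(z\wedge\chi)\,\se Y$. So $\beta$ is exact on the boundary. By Theorem \ref{Thm-MP} and Poincar\'e duality, $H^2(J_v;S_j)$ injects into $H^2(\partial J_v;S_j)$. Hence $-\beta$ has a primitive, and we can make it constant on the boundary by adding an exact form.

A closed constant form $zX+\chi Y$ has $Y\in\ker\se\subset\se S_j$. Its class in $H^1(\langle\gamma\rangle;S_j)=S_j/\se S_j$ is therefore $z(\gamma)X$. By Theorem \ref{Thm-MP}, adding a closed form lets us prescribe each $X_\delta$ modulo $\se S_j$. Adding an exact form then prescribes it exactly.
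\end{proof}

For each $j$ we fix a linear rule $(\beta,\{X_\delta\})\mapsto\omega$. We apply it to $S_j\otimes W$ by tensoring with the identity of $W$.

We use the following classical facts about a compact oriented hyperbolic $2$-orbifold $O$ of genus $g$ and a flat bundle $V$ on it (cf.~\cite{We}, \cite[Chapter 8]{Shi}). The group $H^2(O,\partial O;V)$ is the space of coinvariants of $V$. The \emph{parabolic cohomology} $H^1_!(V)$ is the image of $H^1(O,\partial O;V)$ in $H^1(O;V)$. It is dual to $H^1_!(V^*)$ under the cup product. If $V$ has no nonzero invariants or coinvariants, the dimension of $H^1_!(V)$ is
\begin{equation}\label{parabolic}
p(V)=(2g-2)\dim V+\sum_c\mathrm{codim}\,V^c,
\end{equation}
where $c$ runs over the local monodromies at the cone points and the boundary circles.

\subsection{Bending}

The group $\pi_1(M)$ acts minimally on the Bass--Serre tree of the JSJ decomposition. The action is faithful. Indeed, its kernel is an abelian normal subgroup of every vertex group. So it is trivial if some piece is hyperbolic, and otherwise it lies in two different fiber subgroups.

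\begin{lemma}\label{bending}
Let $\rho:\pi_1(M)\to\GL(\cU)$ be a finite-dimensional complex representation. Suppose that a vector $w_a\in\cU$ and a covector $\varphi_a\in\cU^*$ are assigned equivariantly to the edges $a$ of the tree. Suppose that $\varphi_a(w_a)=0$, and that $\varphi_a(w_{a'})\ne0$ whenever $a\neq a'$ share a vertex. Then $\pi_1(M)$ embeds into $\GL(\cU)$.
\end{lemma}

\begin{proof}
Orient the edges equivariantly, fix a vertex $o$, and put $N_a=w_a\otimes\varphi_a$. If the geodesic from $o$ to $go$ has edges $a_1,\dots,a_l$, set
$$\rho_t(g)=(1\pm tN_{a_1})\cdots(1\pm tN_{a_l})\,\rho(g),$$
where the signs record the directions in which the edges are crossed. Since $N_a^2=0$, this defines a representation for each $t\in\CC$. The coefficient of $t^l$ is nonzero. So for $t$ outside a countable set, $\ker\rho_t$ fixes $o$. Being normal, it fixes the orbit of $o$, and hence the whole tree.
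\end{proof}

\section{Representations of the pieces}\label{Sec-pieces}

In this section we construct representations of one piece whose peripheral behavior is prescribed up to terms of higher degree (Proposition \ref{pieceRep}).

Put $B=\CC[\eps]/(\eps^{12})$, and
$$U=U_1\oplus U_2,\qquad U_1=S_4\otimes B,\qquad U_2=S_1\otimes B.$$
Thus $\dim U=144$. Give $S_4\otimes\eps^i$ the \emph{order} $i+6$, and $S_1\otimes\eps^i$ the order $i+1$. Define
$$\text{degree}=\text{weight}+\text{order}.$$
Both $\se$ and $\eps$ raise degree by one. Over $\CC[\se,\eps]$, the module $U_1$ is generated in degree $2$, and $U_2$ is generated in degree $0$.

The algebra $\End(U)$ of all $\CC$-linear endomorphisms inherits these gradings. It also decomposes by spin, and into four blocks:
\begin{itemize}
\item In the diagonal blocks, order equals $\eps$-degree and is at most $11$. Only these blocks contain spin $0$.
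\item The \emph{upper block} $\Hom(U_2,U_1)$ has spins $3,4,5$. Its order is the $\eps$-degree plus $5$.
\item The \emph{lower block} $\Hom(U_1,U_2)$ has spins $3,4,5$. Its order is the $\eps$-degree minus $5$, and so is at most $6$.
\end{itemize}
We identify the spin $4$ part of each off-diagonal block with $S_4\otimes\End(B)$, and fix a lowest weight vector $\mathsf v\in S_4$.

Call an endomorphism \emph{lowest} if it is a sum of lowest weight vectors. The lowest endomorphisms form a complement to $\im(\ad\,\se)$, and the projection to them is the \emph{lowest part}. A lowest vector of spin $j$ and degree $m$ has order $j+m$. A $B$-linear endomorphism has no spin $0$ component exactly when both of its diagonal blocks have zero trace over $B$.

\begin{definition}\label{datum}
A \emph{datum} at an end $\delta$ is an endomorphism $D_\delta$ of $U$ of one of two sorts.
\begin{itemize}
\item A \emph{standard} datum is $\se+s+r$, where $s$ and $r$ are $B$-linear, lowest, and have no spin $0$ component. The term $r$ has degree at least $3$. The term $s$ is homogeneous of degree $1$, and its off-diagonal blocks have order at least $5$. Their components of order $5$ are $a\mathsf v\otimes1$ in the upper block and $a\mathsf v\otimes\eps^{10}$ in the lower block, with the same $a\in\CC$.
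\item The \emph{exceptional} datum of kind $q\in\{4,5\}$ is block diagonal. On $U_2$ it is $\se$. On $U_1$, in the $B$-basis $\mathsf v,\se\mathsf v,\dots,\se^8\mathsf v$, it is the companion matrix of $t^9-\eps^6t^q$.
\end{itemize}
\end{definition}

An exceptional datum differs from $\se$ by a traceless $B$-linear term of order $6$. It makes $U_1$ a sum of six $\CC[t]$-modules, each with generators $g,g'$ and relations $t^9g=t^qg'$ and $t^9g'=0$. So it has six Jordan blocks of size $q$ and six of size $18-q$ on $U_1$. On $U_2$ it has twelve blocks of size $3$.

\begin{prop}\label{pieceRep}
For each piece $J_v$ there is a rule which assigns to data $\{D_\delta\}$ at its ends a representation $\rho_v:\Gamma_v\to\GL(U)$, with a frame at each boundary torus. The peripheral subgroups act unipotently. If $X_\delta$ and $Y_\delta$ denote the actions of $u_\delta$ and $x_\delta$ in these frames, the following hold.
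\begin{enumerate}
\item The representation preserves the filtration by order, and it acts on the associated graded space through the geometric representation.
\item At a standard end, $X_\delta-D_\delta$ and $Y_\delta-\eps$ have degree at least $3$. For $d\geq2$, their components of degree at most $d+1$ do not change when the terms $r$, at any of the standard ends, are altered in degrees at least $d+1$.
\item At an exceptional end, $X_\delta=D_\delta$, and $Y_\delta-\eps$ has order at least $2$.
\item If $J_v$ is Seifert fibered, then $X_\delta=D_\delta$ and $Y_\delta=\eps$ at all ends. In this case the terms $r$ may also have spin $0$ components, provided that these sum to zero over the ends of $v$.
\end{enumerate}
\end{prop}

The proof occupies the remainder of the section. In Steps 1--4, $J_v$ is hyperbolic.

\medskip\noindent\textbf{Step 1. The recursion.}
Represent $\chi_v$ by a closed $1$-form $\chi$ that is constant on the boundary. Let $\nabla$ be the geometric flat connection on $U$. The operator $\eps$, and the decompositions by order, block and spin, are parallel for $\nabla$. Weight and degree will be used only in the boundary frames. We seek a flat connection
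$$\nabla+\chi\eps+\omega_2+\omega_3+\cdots,$$
where $\omega_k$ is an $\End(U)$-valued $1$-form of order $k$ with no spin $0$ component. On each boundary torus, $\omega_k$ is to be a constant form $zX_k+\chi Y_k$; we omit the index $\delta$. With $\omega_1=0$, flatness means
$$\ud\omega_k=-\beta_k,\qquad
\beta_k=\chi\wedge[\eps,\omega_{k-1}]+\sum_{i+l=k}\omega_i\wedge\omega_l.$$
In such sums $i,l\ge2$. If the equations hold in orders less than $k$, then $\beta_k$ is closed by the Bianchi identity. Its boundary value is $(z\wedge\chi)\,b_k$, where
$$b_k=[X_{k-1},\eps]+\sum_{i+l=k}[X_i,Y_l].$$

Fix a graded complement $B'$ to $\ker(\ad\,\eps)=B$ in $\End(B)$. Stage $k$ of the recursion has two parts.

First we make a \emph{correction}. At each end, let $C_{k-1}$ be the lowest endomorphism of order $k-1$, with coefficients in $B'$, such that $-[C_{k-1},\eps]$ is the lowest part of $b_k$. Add to $\omega_{k-1}$ the closed form that Lemma \ref{solve} assigns to these boundary values. The earlier equations still hold, and now $b_k\in\im(\ad\,\se)$.

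Second, we solve $\ud\omega_k=-\beta_k$ by Lemma \ref{solve}, taking $X_k$ to be the component of $D_\delta$ of order $k$.

Two things are needed for this to work. The form $\beta_k$ must have no spin $0$ component, and the lowest part of $b_k$ must lie in $\im(\ad\,\eps)$.

\medskip\noindent\textbf{Step 2. The obstructions vanish.}
We verify both conditions by induction on the stage, along with the following claims.
\begin{itemize}
\item[(a)] The diagonal blocks are not corrected at stages $k\le10$. So they are $B$-linear in $\omega_2,\dots,\omega_9$, and also in $\omega_{10}$ before stage $11$.
\item[(b)] The off-diagonal blocks of $\omega_k$ vanish for $k\le4$. Those of $\omega_5$ are $\phi\otimes1$ and $\phi\otimes\eps^{10}$, for a single closed $S_4$-valued form $\phi$. Those of $\omega_6$ have no spin $4$ component.
\end{itemize}

We begin with (b). The off-diagonal blocks of the data have order at least $5$. Hence those of $\omega_k$ vanish for $k\le4$, and those of $\omega_5$ are closed and $B$-linear. The two blocks of $\omega_5$ come from the same boundary values by the same linear rule, so they are given by the same form $\phi$. The off-diagonal part of $\beta_6$ is zero. In order $6$, the off-diagonal data have spin $5$, coming from $s$, or spin $3$, coming from $r$.

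It remains to examine the correction at stage $7$. The data of order $2$ are lowest of spin $1$, so $\omega_2$ is closed of spin $1$. Thus $X_2$ and $Y_2$ have weights $-1$ and $1$. Likewise, the off-diagonal parts of $X_5$ and $Y_5$ have weights $-4$ and $4$. The off-diagonal part of $b_7$ comes from $[X_2,Y_5]+[X_5,Y_2]$, and so has weights $\pm3$. Its lowest part has spin $3$. This proves (b).

Next consider spin $0$ in $\beta_k$. It can occur only for $k\le11$. The term $\chi\wedge[\eps,\omega_{k-1}]$ contributes nothing. By (a), the products of diagonal blocks add up to a sum of commutators of $B$-linear forms, which is traceless. By (b), products of off-diagonal blocks occur only in orders $10$ and $11$. In order $11$ the two factors have different spins, so their product has no invariant component. In order $10$ the invariant component in either diagonal block is a multiple of
$$\langle\phi\wedge\phi\rangle\,\eps^{10},$$
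where $\langle\ ,\ \rangle$ is the invariant bilinear form on $S_4$. This bilinear form is symmetric and $\phi$ is a $1$-form, so $\langle\phi\wedge\phi\rangle=0$.

For (a), let $k\le10$, and fix a diagonal block. Let $X',Y'$ be this block of $\se+\sum_{i<k}X_i$ and of $\eps+\sum_{i<k}Y_i$. They are $B$-linear, and $[X',Y']$ vanishes in orders less than $k$. Let $b'$ be its component of order $k$. The identities $\tr_B(X'^m[X',Y'])=0$ give $\tr_B(\se^mb')=0$ for all $m\ge0$. Since $\se$ is a regular nilpotent on $S_4$ and on $S_1$, it follows that $b'\in\im(\ad\,\se)$. For $k<10$, the element $b'$ is the whole diagonal block of $b_k$. For $k=10$ there is a further term, coming from the off-diagonal blocks of $X_5$ and $Y_5$. It has weight zero and no spin $0$ component, so it also lies in $\im(\ad\,\se)$. This proves (a).

Finally, $\im(\ad\,\eps)$ contains every element of $\End(B)$ of positive $\eps$-degree, by the representation theory of $\mathfrak{sl}_2$. The diagonal blocks of $b_k$ have $\eps$-degree $k$. Its off-diagonal blocks vanish for $k\le6$. For $k\ge7$ the lower block is zero, and the upper block has $\eps$-degree $k-5$. So $C_{k-1}$ always exists.

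The recursion ends, since orders are bounded. Let $\rho_v$ be the monodromy of the resulting connection. It satisfies (1), and at each end
$$X_\delta=D_\delta+\sum_kC_k,\qquad Y_\delta=\eps+\sum_{k\ge2}Y_k.$$

\medskip\noindent\textbf{Step 3. Standard ends.}
As $D_\delta$ is $B$-linear, the equation $[X_\delta,Y_\delta]=0$ reads in order $k$:
\begin{equation}\label{boundaryEq}
[\se,Y_k]+[C_{k-1},\eps]+\sum_{i+l=k}[X_i,Y_l]=0.
\end{equation}
The first term lies in $\im(\ad\,\se)$. The second is lowest, and it determines $C_{k-1}$.

We show by induction on $k$ that $C_{k-1}$ and $Y_k$ have degree at least $3$. The sum in \eqref{boundaryEq} has degree at least $1+3$. So in degrees at most $2$, the term $C_{k-1}$ vanishes and $Y_k$ is a sum of highest weight vectors. But a highest weight vector of order $k$ and spin $j\ge1$ has degree $k+j\ge3$. This completes the induction.

Now alter the data in degrees at least $d+1$, and write $\Delta$ for the resulting changes. The data change only in orders at least $d+2$. Hence $\omega_k$ is unchanged for $k\le d+1$, including its correction. We claim that $\Delta C_{k-1}$ and $\Delta Y_k$ have degree at least $d+3$. By induction on $k$, the change in the sum in \eqref{boundaryEq} has degree at least $d+4$. So in degrees at most $d+2$, the term $\Delta C_{k-1}$ vanishes and $\Delta Y_k$ is a sum of highest weight vectors. Such vectors have degree at least $k+1$, and $\Delta Y_k=0$ unless $k\ge d+2$. This proves the claim, and hence (2).

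\medskip\noindent\textbf{Step 4. Exceptional ends.}
We show by induction that no correction is made at an exceptional end. If none has been made before stage $k$, the $X_i$ at this end are block diagonal. Then the trace argument for (a) applies for all $k\le11$, so the diagonal blocks need no correction.

For the upper block, consider the operator $Z\mapsto[D_\delta,Z]$ on $\Hom(U_2,U_1)$. It preserves the filtration by order, and its associated graded operator is $\ad\,\se$. Both $D_\delta$ and $\se$ have twelve Jordan blocks of size $3$ on $U_2$, and twelve blocks of size at least $3$ on $U_1$. So the two operators have kernels of the same dimension, and thus the same rank. It follows that the leading term of any $[D_\delta,Z]$ lies in $\im(\ad\,\se)$. If the upper block of $b_k$ is nonzero, it is such a leading term, with $Z$ the upper block of $\sum_{i<k}Y_i$. So no correction is needed. This proves (3).

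\medskip\noindent\textbf{Step 5. Seifert fibered pieces.}
Run the recursion on $O_v$, without the term $\chi\eps$ and without corrections. For $j\ge1$ we have $H^2(O_v,\partial O_v;S_j)=0$. So every $S_j$-valued $2$-form has a primitive with prescribed boundary values $z_\delta X_\delta$, and we again choose it by a linear rule. In spin $0$ we use closed scalar forms with the prescribed periods, which exist because the periods sum to zero. All the forms are $B$-linear, and (b) holds. Thus $\beta_k$ has no spin $0$ component, as in Step 2. Pull the monodromy back to $\Gamma_v$ and multiply it by the character $\exp(\chi_v\eps)$. This gives (4), and finishes the proof of Proposition \ref{pieceRep}.

\section{Matching along the tori}\label{Sec-matching}

We now choose the classes $\chi_v$ and the data so that neighboring representations agree.

\begin{prop}\label{matching}
There are classes $\chi_v$, and a set of Seifert fibered vertices called \emph{exceptional}, with the following properties. No edge has both ends at exceptional vertices. For each $q\in\{4,5\}$, there are data at the ends of the non-exceptional vertices such that:
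\begin{enumerate}
\item an end opposite an exceptional vertex carries the exceptional datum of kind $q$;
\item on every torus between non-exceptional pieces, the two representations given by Proposition \ref{pieceRep} are isomorphic.
\end{enumerate}
\end{prop}

\subsection{The classes $\chi_v$}

For an end $\delta$, put
$$\alpha_\delta=\chi_\delta(x_{\bar\delta}).$$
An edge with no exceptional vertex is called \emph{generic} if $\alpha_\delta$ and $\alpha_{\bar\delta}$ are both nonzero, and \emph{balanced} if both vanish. A vertex is \emph{active} if it is hyperbolic, or is joined to a hyperbolic vertex by a balanced edge.

\begin{lemma}\label{classes}
The classes $\chi_v$ and the exceptional vertices can be chosen so that:
\begin{enumerate}
\item if $\bar\delta$ is at an exceptional vertex, then $\delta$ is not, and $\alpha_\delta=0$;
\item every other edge is generic or balanced, and an edge between hyperbolic vertices is generic;
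\item every active Seifert fibered vertex lies on a generic edge;
\item on a generic edge with an active vertex, $\alpha_\delta\alpha_{\bar\delta}$ is not in the real interval $(0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
At hyperbolic vertices choose any real classes as in Subsection \ref{Subsec-pieces}. An edge between hyperbolic vertices is then generic, since $[x_\delta]$ and $[x_{\bar\delta}]$ are not real.

At a Seifert fibered vertex $v$, choose on each $T_\delta$ a curve $c_\delta$ projecting homeomorphically to the oriented boundary circle. The numbers $w_\delta=\chi_v(c_\delta)$ can be prescribed subject to one equation $\sum w_\delta=k_v$, where $k_v$ is rational. Orient the base and the fiber so that $[u_\delta]\in\mathbf D_\delta$ means $\mathrm{Im}\,w_\delta\ge0$. One choice does this for all the ends of $v$. There is a unique value $w^0_\delta$ for which $\alpha_\delta=0$. It is real if the neighboring piece is Seifert fibered, and has negative imaginary part if that piece is hyperbolic.

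Call $v$ \emph{chargeless} if $\sum w^0_\delta=k_v$. Such a vertex has no hyperbolic neighbor, and we take $w_\delta=w_\delta^0$ at all its ends.

For any other Seifert fibered vertex $v$, let $I$ be the set of its ends $\delta$ such that $\bar\delta$ is at a hyperbolic or chargeless vertex and $\alpha_{\bar\delta}=0$. If $I$ contains all the ends, declare $v$ exceptional and choose $\chi_v$ arbitrarily. Otherwise take $w_\delta=w^0_\delta$ for $\delta\in I$. The remaining $w_\delta$ then have a prescribed sum. Its imaginary part is nonnegative, and is positive if $v$ is active. Divide this imaginary part equally among them, and choose the real parts so that $w_\delta\ne w_\delta^0$. If only one end remains, the last condition is automatic because $v$ is not chargeless. This gives (1)--(3).

On a generic edge we now have $[x_\delta],[u_\delta]\in\mathbf D_\delta$ and $[x_{\bar\delta}],[u_{\bar\delta}]\in\mathbf D_{\bar\delta}$. If a vertex is active, one of these four points is not real. In the coordinate $z_\delta/\chi_\delta$ the first two points are $0$ and $\infty$. The ratio of the fourth to the third is $-\alpha_\delta\alpha_{\bar\delta}/(1-\alpha_\delta\alpha_{\bar\delta})$. If (4) failed, the two pairs would therefore be linked on a round circle other than the real one. This is impossible, since the two discs would cut that circle into two arcs with disjoint interiors, each containing one pair.
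\end{proof}

\subsection{Graded models}

Fix a generic or balanced edge. Write $x=x_\delta$, $y=x_{\bar\delta}$ and $R=\CC[x,y]$. Note that $y-\alpha_\delta x$ is a nonzero multiple of $u_\delta$. The \emph{model} of the edge is the graded $R$-module
$$\bar U=R/(G_0,x^{12})\ \oplus\ R/(G_2,x^{12}),$$
whose summands are generated in degrees $0$ and $2$ respectively. The forms $G_0$ and $G_2$ are as follows.

For a generic edge, choose $\mu,\nu$ with $\nu-\mu=12\alpha_\delta$ and $\mu\nu=-\alpha_\delta/\alpha_{\bar\delta}$. They are distinct and nonzero, and
\begin{equation}\label{munu}
\nu^{-1}-\mu^{-1}=12\alpha_{\bar\delta},\qquad
\frac\nu\mu+\frac\mu\nu=2-144\,\alpha_\delta\alpha_{\bar\delta}.
\end{equation}
Put
$$G_0=\frac{y^{12}-\mu^{12}x^{12}}{y-\mu x},\qquad G_2=y-\nu x.$$
For a balanced edge, put
$$G_0=y^3-x^3,\qquad G_2=\frac{y^{12}-x^{12}}{y^3+x^3}.$$

In all cases $G_i$ divides $y^{12}-cx^{12}$ for some $c\ne0$, so $(G_i,x^{12})=(G_i,y^{12})$. Thus $\bar U$ is free of rank $12$ over $\CC[x]/(x^{12})$, and also over $\CC[y]/(y^{12})$. By \eqref{munu}, the construction is symmetric in the two ends, with $\mu,\nu$ replaced by their inverses.

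\begin{lemma}\label{cubic}
Let $\mu,\nu\in\CC$ be not both zero. There is a monic cubic in $t$, having $\nu$ as a root and with sum of roots $(\nu-\mu)/4$, modulo which $(t^{12}-\mu^{12})/(t-\mu)$ has remainder of degree exactly one.
\end{lemma}

\begin{proof}
Let $r_1,r_2$ be the other two roots. The condition on the sum says that $\mu,r_1,r_2$ are the roots of
$$t^3-\sigma t^2-\kappa t-\gamma,\qquad \sigma=\tfrac34(\mu-\nu),\quad\gamma=\mu^3-\sigma\mu^2-\kappa\mu,$$
where $\kappa$ is a free parameter. Let $h_m$ be the complete symmetric polynomial of degree $m$. By divided differences, the coefficient of $t^2$ in the remainder is $P(\kappa)=h_9(\mu,\nu,r_1,r_2)$. When this vanishes, the coefficient of $t$ is $Q(\kappa)=h_{10}(\mu,r_1,r_2)$. Both lie in $\ZZ[\frac12][\mu,\nu,\kappa]$. We need a root of $P$ that is not a root of $Q$.

Reduce modulo $3$, so that $\sigma=0$. Modulo the displayed cubic we have $t^3\equiv\kappa(t-\mu)+\mu^3$ and $t^9\equiv\kappa^4(t-\mu)+\mu^9$. The product of these two linear polynomials is the remainder of $t^{12}$. Its leading coefficient is $Q$, and the quotient of the division, evaluated at $\nu$, is $P$. With $\vartheta=\nu-\mu$, this gives
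$$Q\equiv\kappa^5,\qquad
P\equiv\nu^9+(\vartheta\kappa+\mu^3)(\kappa^3+\vartheta^2\kappa^2+\vartheta^4\kappa+\vartheta^6)\pmod 3.$$

Extend the $3$-adic valuation to $\CC$. By homogeneity we may assume that $\mu,\nu$ are integral and that one of them is a unit. In the residue field, the coefficients of $\kappa^4$, $\kappa^3$ and $1$ in $P$ are
$$\vartheta,\qquad\nu^3,\qquad\nu^9+\mu^3\vartheta^6.$$
At least two of them are nonzero. So the reduction of $P$ has a nonzero root, and $P$ has a root that is a unit. At this root $Q$ is a unit.
\end{proof}

\begin{lemma}\label{model}
There is a graded isomorphism $\bar U\cong U$ under which $x$ becomes $\eps$ and $u_\delta$ becomes a standard datum $\se+s$. For a generic edge the coefficient $a$ is nonzero. For a balanced edge the two summands of $\bar U$ become $U_2$ and $U_1$.
\end{lemma}

\begin{proof}
Write $u=u_\delta$, and suppose first that the edge is generic. Let $F_2=G_2H$ be the homogenization of the cubic in Lemma \ref{cubic}. Then $G_0=F_2K-A$, where $K$ has degree $8$ and $A=x^{10}(cy+c'x)$ with $c\ne0$. Put $F_1=G_2K$. Consider the module over $R/(x^{12})$ with generators $g_1,g_2$ of degrees $2,0$ and relations
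$$F_1g_1+Ag_2=0,\qquad G_2g_1+F_2g_2=0.$$
Passing to the generators $g_2$ and $g_1+Hg_2$ shows that this module is $\bar U$. The elements $u^ig_1$ for $i<9$ and $u^ig_2$ for $i<3$ span it over $\CC[x]/(x^{12})$, so they form a basis. Identify them with the vectors obtained by applying $\se^i$ to lowest weight vectors of $S_4$ and $S_1$.

Then $u=\se+s_0$, with $s_0$ a $B$-linear operator of degree $1$. The roots $y/x$ of $F_2$ sum to $3\alpha_\delta$. Those of $G_0$ sum to $-\mu$, so those of $F_1$ sum to $\nu-\mu-3\alpha_\delta=9\alpha_\delta$. Hence $F_1$ and $F_2$, as polynomials in $u$, have zero subleading coefficient, and $s_0$ has order at least $2$.

The off-diagonal blocks of $s_0$ have order at least $5$. Their components of order $5$ are nonzero multiples of the elementary maps $u^2g_2\mapsto ug_1$ and $u^8g_1\mapsto\eps^{10}ug_2$. Neither lies in $\im(\ad\,\se)$, because they have nonzero trace pairing with the $\se$-equivariant maps determined by $g_1\mapsto ug_2$ and $g_2\mapsto u^7g_1$, respectively.

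Conjugate successively by $B$-linear operators $1+Z$, with $Z$ of degree $0$ and of order $2,3,\dots$, to remove the parts of $s_0$ in $\im(\ad\,\se)$. The result $s$ is lowest. It has no spin $0$ component, since that would have order $1$. Its off-diagonal blocks still have order at least $5$, and their lowest parts in order $5$ are unchanged. Finally, conjugating by a scalar on $U_1$ makes these two nonzero coefficients equal.

For a balanced edge, $u$ is a multiple of $y$, and $G_0,G_2$ have zero subleading coefficient. Apply the same normalization to the companion matrix of $u$ on each summand. Here $a=0$.
\end{proof}

\subsection{First-order deformations}

Fix $d\ge2$, and let $\mathcal X_d$ be the part of degree $d$ of $\Ext^1_R(\bar U,\bar U)$. It consists of the pairs $(\xi,\eta)$ of endomorphisms of degree $d+1$ with $[\xi,y]+[x,\eta]=0$, modulo the pairs $([Z,x],[Z,y])$. Let $V_x\subset\mathcal X_d$ consist of the classes of the pairs $(0,\eta)$, and define $V_y$ similarly. Since $\bar U$ is free over $\CC[x]/(x^{12})$, a class lies in $V_x$ exactly when $x^{12}$ kills the corresponding extension. The same holds for $y$.

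\begin{lemma}\label{transverse}
We have $V_x+V_y=\mathcal X_d$.
\end{lemma}

\begin{proof}
Let $L=R/(G,x^{12})$ and $N$ be summands of $\bar U$, and write $y^{12}=cx^{12}+hG$. Lift the generator of $L$ to an element $g$ of an extension of $L$ by $N$. The extension is described by the pair
$$(n_1,n_2)=(Gg,\,x^{12}g)\in N\times\ann_N(G),$$
and all such pairs occur. The class lies in $V_x$ if $n_2=0$, and in $V_y$ if $cn_2+hn_1=0$. The element $n_2$ has degree at least $12+d\ge14$. So it suffices to show that $\ann_N(G)=hN$ in degrees at least $14$.

For a generic edge, the summand defined by $G_2$ has top degree $13$. So we may assume $N=R/(G_0,x^{12})$. If $G=G_0$, then $h=y-\mu x$, and $N/hN\cong\CC[x]/(x^{11})$ has top degree $10$. Suppose $G=G_2$. The ring $N$ is Gorenstein with socle in degree $21$. So $\ann_N(G)$ is dual to $N/GN$, which is $\CC[x]/(x^{11})$ or $\CC[x]/(x^{12})$. Hence $\ann_N(G)$ is a cyclic $\CC[x]$-module. It contains $h$, which has degree $11$ and is nonzero in $N$ because $\nu\ne\mu$. Thus $h$ generates it in degrees at least $11$.

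For a balanced edge, the summand defined by $G_0$ has top degree $13$. So we may assume $N=R/(G_2,x^{12})$, which is generated in degree $2$. If $G=G_2$, then $h=y^3+x^3$, and $N/hN\cong R/(h,x^9)$ has top degree $2+10$. Suppose $G=G_0$, which divides $G_2$. Then $\ann_N(G)=(G_2/G_0)N$ is a copy of $R/(G_0,x^{12})$ generated in degree $8$. We have $h=(y^3+x^3)G_2/G_0$. So $\ann_N(G)/hN\cong R/(G_0,x^3)$ has top degree $8+4$.
\end{proof}

Identify $\bar U$ with $U$ by Lemma \ref{model}. Let $W_x\subset V_x$ consist of the classes $(0,r)$ in which $r$ is $B$-linear and lowest, with no spin $0$ component. These are the classes obtained by varying a standard datum at $\delta$ in degree $d+1$. Define $W_y$ similarly, using the identification belonging to the end $\bar\delta$.

\begin{lemma}\label{available}
Every class in $V_x$ is represented by $(0,r)$ with $r$ lowest and $B$-linear, and similarly for $V_y$. Moreover:
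\begin{enumerate}
\item for a generic edge with an active vertex, $W_x+W_y=\mathcal X_d$;
\item for a balanced edge, $W_x+V_y=\mathcal X_d$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a cocycle $(0,\eta)$, the operator $\eta$ is $B$-linear. Subtracting terms $[\se+s,Z]$, with $Z$ being $B$-linear of degree $d$ and of increasing order, makes it lowest. This proves the first assertion.

The $B$-trace of $\eta$ is a multiple of $x^{d+1}$. Its coefficient defines a linear functional $\tr_x$ on $V_x$, and $\tr_y$ is defined on $V_y$ in the same way. If $d\ge11$, there are no spin $0$ components of degree $d+1$, and Lemma \ref{transverse} finishes the proof. So assume $d\le10$.

(1) We first show that $W_x=\ker\tr_x$. It suffices to find a lowest coboundary whose two block traces are nonzero; they are necessarily opposite. Let $Z$ be the highest weight vector of spin $4$ in the lower block, multiplied by $\eps^{d+1}$. It has degree $d$ and order $d-4$. Then $[\se+s,Z]=[s,Z]$ has order at least $d-2$. Its block traces are nonzero multiples of $a\eps^{d+1}$. To make it lowest, we subtract terms $[\se+s,Z']$ with $Z'$ of order at least $d-2$. The block traces of such a term come from off-diagonal products, so they have order at least $d+3$. But a spin $0$ element of degree $d+1$ has order $d+1$. Hence the block traces are unchanged, as required.

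By Lemma \ref{transverse}, it remains to show that $(\tr_x,\tr_y)$ maps $V_x\cap V_y$ onto $\CC^2$. On either summand of $\bar U$, let $Z$ be $x^d$ times the degree operator. Its coboundary is $(x^{d+1},x^dy)$. So on that summand $(0,x^dy)$ and $(-x^{d+1},0)$ represent the same class, which lies in $V_x\cap V_y$. The traces of this class are $\sum\lambda$ and $-\sum\lambda^{-d-1}$, where $\lambda$ runs over the roots $y/x$ of the form defining the summand. The two summands give the vectors
$$(-\mu,\ \mu^{-d-1})\quad\text{and}\quad(\nu,\ -\nu^{-d-1}).$$
They are independent unless $(\nu/\mu)^{d+2}=1$. In that case \eqref{munu} would give $0<\alpha_\delta\alpha_{\bar\delta}\le4/144$, contrary to Lemma \ref{classes}(4).

(2) Here $s$ is block diagonal. So $W_x$ consists of the classes $(0,\eta)$ whose two block traces vanish. On either summand, the class of $(0,x^{d-2}y^3)$ lies in $V_x\cap V_y$, since it changes $y^{12}$ by $12x^{d-2}y^{14}=0$. Its trace is $\sum\lambda^3=3$. Hence $V_x=W_x+(V_x\cap V_y)$, and Lemma \ref{transverse} applies.
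\end{proof}

\subsection{Proof of Proposition \ref{matching}}

Choose the classes and the exceptional vertices by Lemma \ref{classes}. Put the exceptional datum of kind $q$ at every end opposite an exceptional vertex. At the ends of the generic and balanced edges, start with the data $\se+s$ of Lemma \ref{model}.

By Proposition \ref{pieceRep}(2), each of these edges then has two $R$-module structures on the vector space $\bar U$. In both, the operators $x,y$ agree with those of the model in degrees at most $2$. Suppose that for some $d\ge2$ the two structures agree in degrees at most $d$ on every edge, after one of them is conjugated by an operator of the form $1+(\text{positive degree})$. Their difference in degree $d+1$ is a cocycle, and so defines a class in $\mathcal X_d$.

Now alter the data in degree $d+1$. By Proposition \ref{pieceRep}(2), the agreement in lower degrees is preserved. Moreover, the class of an edge changes only through the alterations at its own two ends, and at each end it can be changed by any element of $W_x$ or $W_y$, respectively. We make all the classes vanish as follows.

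First consider each balanced edge with a hyperbolic end $\delta$. Its other end is at an active Seifert fibered vertex $v$. By Lemma \ref{available}(2) we can kill the class, if we allow the alteration at $\bar\delta$ to have a spin $0$ component. To keep the condition in Proposition \ref{pieceRep}(4), subtract this component from the datum at an end of $v$ on a generic edge. Such an end exists by Lemma \ref{classes}(3).

Next kill the classes on the generic edges with an active vertex, using Lemma \ref{available}(1).

Every remaining edge has Seifert fibered pieces on both sides, and its data are never altered. By Proposition \ref{pieceRep}(4), both of its structures equal the model.

All the differences in degree $d+1$ are now coboundaries. Conjugating by operators $1+Z$, with $Z$ of degree $d$, removes them. Since degrees are bounded, the induction ends with isomorphic modules on every generic or balanced edge. This proves Proposition \ref{matching}.

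\section{The exceptional pieces}\label{Sec-exceptional}

In this section we extend the construction over the exceptional pieces, and obtain the following.

\begin{prop}\label{mainCase}
If $M$ satisfies $(*)$, then $\pi_1(M)$ embeds into $\GL(288^2,\CC)$.
\end{prop}

Apply Proposition \ref{matching} with $q=4$ and with $q=5$, and take the direct sum. Every non-exceptional $\Gamma_v$ then acts on $\widehat U=U\oplus U$, and by conjugation on
$$\cU=\End(\widehat U).$$
Each JSJ torus carries a unipotent representation on $\widehat U$, well defined up to isomorphism.

On each torus choose an element $\tau$ of the fundamental group with $z_\delta(\tau)\neq0$ and $z_{\bar\delta}(\tau)\ne0$. Let $w\in\cU$ be the logarithm of its action on $\widehat U$, and put $\varphi=\tr(w\,\cdot\,)$. Both are invariant under the torus group, and $\varphi(w)=0$.

The nonvanishing condition of Lemma \ref{bending} holds at a non-exceptional vertex. Indeed, $\varphi_a(w_{a'})=\tr(w_aw_{a'})$ can be computed on the associated graded space of Proposition \ref{pieceRep}(1). There it is a nonzero multiple of the Killing pairing of two nonzero nilpotents of $\mathfrak{sl}_2$. These belong to different parabolic fixed points, so the pairing is nonzero.

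It remains to define an action on $\cU$ of each exceptional $\Gamma_v$, with the given peripheral restrictions and with the same nonvanishing property. The actions of the vertex groups will then assemble into a representation of $\pi_1(M)$, and Lemma \ref{bending} will prove Proposition \ref{mainCase}. Fix an exceptional vertex $v$, with fiber $h$, and put $\pi=\pi_1(O_v)$.

\medskip\noindent\textbf{Step 1. The boundary modules.}
Let $\delta$ be an end of $v$. As $\alpha_{\bar\delta}=0$, the fiber $h$ is a nonzero multiple of $u_{\bar\delta}$. So it acts on each copy of $U$ as a multiple of the exceptional datum $D$.

We claim that $Y_{\bar\delta}$ induces a regular nilpotent on the multiplicity space of the Jordan blocks of $D$ of each size. The three sizes $q$, $18-q$ and $3$ are different, so the off-diagonal blocks of $Y_{\bar\delta}$ do not contribute. The multiplicity spaces are subquotients of the spaces $U_i/DU_i\cong B$. On these, by Proposition \ref{pieceRep}(3), the diagonal blocks of $Y_{\bar\delta}$ act as $\eps$ plus an operator that raises the $\eps$-adic filtration by at least two. This is a regular nilpotent, which proves the claim. The same holds for $u_\delta$, since modulo $h$ it is a nonzero multiple of $x_{\bar\delta}$.

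Thus at all the ends of $v$ we can identify $\widehat U$ with one space
$$\bigoplus_{i=1}^6E_i\otimes N_{s_i},\qquad (s_1,\dots,s_6)=(3,4,14,3,5,13).$$
Here $h$ acts on $N_s$ as a Jordan block of size $s$, and each $E_i$ is an irreducible $\mathfrak{sl}_2$-module of dimension $6$ or $12$. The operator $u_\delta$ induces $\se$ on each $E_i$.

Grade $N_s$ symmetrically about zero, so that $h$ raises the grading by $2$. We call this grading the \emph{level}. An operator commuting with $h$ has only components of nonnegative level, and its component of level zero is its action on the multiplicity spaces. By the Clebsch--Gordan rule,
$$\cU=\bigoplus_\kappa\cE_\kappa\otimes N_{s(\kappa)},$$
where each $\cE_\kappa$ has the form $\Hom(E_i,E_{i'})$. The component of level zero of $u_\delta$ acts on each $\cE_\kappa$ as $\ad\,\se$. The product $N_{14}\otimes N_{14}$ contains all odd sizes up to $27$, and $N_{14}\otimes N_{13}$ contains all even sizes up to $26$. So \emph{the sizes $s(\kappa)$ that occur are exactly $1,2,\dots,27$.}

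\medskip\noindent\textbf{Step 2. Actions on the multiplicity spaces.}
In \eqref{parabolic} for $V=S_5$, a boundary circle contributes $10$, a cone point of order two contributes $6$, and any other cone point contributes at least $8$. As $O_v$ is hyperbolic with nonempty boundary, it follows that $p(S_5)\ge2$. Also $p(S_j)\ge0$ for $j\ge1$, and $p(S_0)\ge-2$.

Let $\tilde\pi$ be the preimage of $\pi$ in $\mathrm{SL}(2,\CC)$, and let $m$ be $6$ or $12$. Consider the representations $\tilde\pi\to\mathrm{SL}(m,\CC)$ near the irreducible geometric one that have the same boundary conjugacy classes. They form a manifold. Modulo conjugation it has dimension $p(\mathfrak{sl}_m)\ge p(S_5)>0$, cf.~\cite{We}. We equip these representations with boundary frames, near the geometric frames, in which the boundary monodromies are unchanged.

For every $\kappa$, let $\pi$ act on $\cE_\kappa=\Hom(E_i,E_{i'})$ through two such framed deformations $E,E'$. We choose them independently of each other and independently for different $\kappa$. These choices range over a connected complex manifold. We claim that the following hold outside a countable union of proper analytic subsets.
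\begin{itemize}
\item[(i)] The $\cE_\kappa$ are irreducible and pairwise non-isomorphic.
\item[(ii)] For $\kappa\ne\kappa'$, we have $H^1_!(\Hom(\cE_\kappa,\cE_{\kappa'}))\ne0$.
\item[(iii)] Any action of $\Gamma_v$ on $\cU$ that has the given boundary modules, and induces these framed actions on the multiplicity spaces, satisfies the nonvanishing condition of Lemma \ref{bending} at $v$.
\end{itemize}

For (i), the representation $E$ is irreducible, and the Lie algebra of the Zariski closure of its image contains a regular nilpotent. This Lie algebra acts semisimply and indecomposably, hence irreducibly. It is simple, because a nontrivial tensor product has no regular nilpotent. The same applies to $E'$. By Goursat's lemma, either the Lie algebra for the pair $(E,E')$ is the product of the two, or it is the graph of a $\pi$-equivariant isomorphism. In the first case $\Hom(E,E')$ is irreducible. In the second, Schur's lemma leaves only finitely many possibilities for the projective class of $E'$, once $E$ is given. So irreducibility holds generically. Next, $E'$ is a constituent of $\Hom(E,E')\otimes E$. So the isomorphism class of $\cE_\kappa$ is not constant as $E'$ varies, and the $\cE_\kappa$ are generically non-isomorphic.

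For (ii), the dimension in question is given by \eqref{parabolic}, by (i). That formula depends only on the local monodromies, so we may evaluate it at the geometric representations. There $\cE_\kappa=\bigoplus_{j\in I}S_j$, where $I$ is one of the intervals $[0,5]$, $[3,8]$, $[0,11]$. In the tensor product of two such sums, $S_0$ occurs at most $12$ times. The representation $S_5$ occurs once for each pair $(j,j')$ with $|j-j'|\le5\le j+j'$, and so at least $21$ times. Hence the dimension is at least $42-24>0$.

For (iii), every $w_{a'}$ is killed by $h$, and every $\varphi_a$ vanishes on the image of $h$. So $\varphi_a(w_{a'})$ depends only on the framed action on the multiplicity space of the blocks of size one. It is thus an analytic function of our choices. At the geometric representations it equals $\sum_is_i\,\tr_{E_i}(nn')$, for two nonzero nilpotents $n,n'\in\mathfrak{sl}_2$ with different fixed points. This is nonzero. There are only countably many pairs of edges, so the claim follows.

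Fix a choice satisfying (i)--(iii).

\medskip\noindent\textbf{Step 3. Lifting to $\cU$.}
Let $\cA=\bigoplus_{k\ge0}\cA_k$ be the centralizer of $h$ in $\End(\cU)$, graded by level. Step 2 gives a representation of $\pi$ in $\cA_0^\times$, which makes each $\cA_k$ a framed flat bundle on $O_v$. We seek $\cA_k$-valued forms $\omega_k$, for $k\ge1$, such that
$$\ud\omega_k=-\sum_{i+l=k}\omega_i\wedge\omega_l\qquad(i,l\ge1).$$
On the boundary circle at $\delta$, the form $\omega_k$ must be $z_\delta$ times the component of level $k$ of the action of $u_\delta$ on $\cU$.

The obstruction at level $k$ lies in $H^2(O_v,\partial O_v;\cA_k)$, the space of coinvariants of $\cA_k$. By (i), only the diagonal blocks $\End(\cE_\kappa)\otimes\CC[h]/(h^{s(\kappa)})$ have coinvariants. So there is no obstruction at odd levels. At level $2i$ the obstruction consists of one number $o_{\kappa,i}$ for each $\kappa$ with $s(\kappa)>i$. It is obtained by integrating the trace of the coefficient of $h^i$ in that block.

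For each $\kappa$ with $s(\kappa)\ge2$, choose $\kappa'$ with $s(\kappa')=s(\kappa)-1$. This is possible by Step 1. There are $h$-equivariant maps $\mathsf p:N_{s(\kappa)}\to N_{s(\kappa')}$ and $\mathsf i:N_{s(\kappa')}\to N_{s(\kappa)}$, both of level one, with $\mathsf{ip}=h$. By (ii) and duality, there are closed forms $\xi_\kappa$ and $\eta_\kappa$ that vanish on the boundary, take values in $\Hom(\cE_\kappa,\cE_{\kappa'})$ and $\Hom(\cE_{\kappa'},\cE_\kappa)$ respectively, and satisfy $\int\tr(\eta_\kappa\wedge\xi_\kappa)\ne0$.

Choose a solution $\omega_1$, and write $\theta_\kappa\otimes\mathsf p$ for its component from $\kappa$ to $\kappa'$. By adding multiples of $\xi_\kappa\otimes\mathsf p$, we arrange that
$$c_\kappa=\int_{O_v}\tr(\eta_\kappa\wedge\theta_\kappa)\ne0.$$

Suppose the equations are solved below level $2i$. Adding $\lambda\,\eta_\kappa\otimes\mathsf ih^{i-1}$ to $\omega_{2i-1}$ preserves them. It also preserves the boundary values and all the forms $\theta_\kappa$. It changes $o_{\kappa,i}$ by $\pm\lambda c_\kappa$, and the only other obstruction at this level that it can change is $o_{\kappa',i}$. When $i=1$, products of two added terms contribute nothing, since each of them raises the size. Working downward in $s(\kappa)$, we can therefore make every $o_{\kappa,i}$ vanish.

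We obtain a representation $\pi\to\cA^\times$. Pull it back to $\Gamma_v$ and multiply it by the character $\exp(\chi_vh)$. The result has the given boundary modules, and it satisfies the nonvanishing condition by (iii). This finishes the proof of Proposition \ref{mainCase}.

\section{Proof of the main theorem}\label{Sec-mainProof}

It remains to reduce Theorem \ref{main} to Proposition \ref{mainCase}. Recall that if a subgroup of index two embeds into $\GL(m,\CC)$, then the whole group embeds into $\GL(2m,\CC)$ by induction of representations.

\begin{lemma}\label{geometric}
The fundamental group of a closed geometric $3$-manifold embeds into $\GL(178,\CC)$.
\end{lemma}

\begin{proof}
The isometry groups of $\mathrm{Nil}$ and $\mathrm{Sol}$ act affinely on $\RR^3$ in suitable coordinates. Those of the constant curvature and product geometries embed into $\GL(5,\RR)$.

In the remaining geometry $\widetilde{\mathrm{SL}}_2$, a subgroup $\Gamma$ of index at most two is a central extension by $\ZZ$ of a cocompact Fuchsian group $\pi$, with nonzero rational Euler class. Let $O$ be the quotient orbifold. By \eqref{parabolic},
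$$p(S_j)\ge2j\,|\chi(O)|-2\ge j/21-2,$$
so $H^1(\pi;S_{43})\ne0$. Choose two cocycles whose cup product is nonzero in $H^2(\pi;\CC)\cong\CC$. This class is a nonzero multiple of the Euler class. So on $\Gamma$ the cup product is the coboundary of a cochain that is nonzero on the fiber. The two cocycles and this cochain are the off-diagonal entries of a block triangular representation of $\Gamma$ on $\CC\oplus S_{43}\oplus\CC$. The middle block is faithful on $\pi$, and the fiber acts as a nontrivial unipotent. So $\Gamma$ embeds into $\GL(89,\CC)$.
\end{proof}

\begin{lemma}\label{irreducible}
The fundamental group of a closed orientable irreducible $3$-manifold $M$ embeds into $\GL(2\cdot288^2,\CC)$.
\end{lemma}

\begin{proof}
By Lemma \ref{geometric} we may assume that $M$ is not geometric. By geometrization, each JSJ piece is hyperbolic, or Seifert fibered over a hyperbolic orbifold, or a twisted $I$-bundle over the Klein bottle. Fiber the pieces of the last sort over the M\"obius band.

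On each Seifert fibered piece, reversal of the fiber defines a homomorphism to $\ZZ/2$ that is trivial on the boundary tori. These homomorphisms extend to $\pi_1(M)$. In the corresponding cover, of degree at most two, all the base orbifolds are orientable, and the twisted $I$-bundles become collars of tori. The geometric decomposition lifts to that of the cover, so the cover satisfies $(*)$. Now apply Proposition \ref{mainCase}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{limits}]
Let $M$ be closed and orientable. By the prime decomposition, $\pi_1(M)$ is a free product of infinite cyclic groups and groups as in Lemma \ref{irreducible}. A free product of linear groups of degree $m$ in characteristic zero is linear of degree $m+1$ in characteristic zero \cite{Ni,Weh}. The matrix entries of a countable linear group generate a countable field, which embeds into $\CC$. So $\pi_1(M)$ embeds into $\GL(2\cdot288^2+1,\CC)$.

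Passing to the orientation cover shows that the group of any closed $3$-manifold embeds into $\GL(n,\CC)$, where
$$n=2\,(2\cdot288^2+1)=331778.$$
A compact $3$-manifold with boundary is a retract of its double, so the same holds for its group. By Scott's core theorem \cite{Sc}, it holds for every finitely generated subgroup of any $3$-manifold group.

Finally, let $G$ be as in Corollary \ref{limits}; this includes all $3$-manifold groups. Exhaust $G$ by an increasing sequence of finite subsets $F_i$. By the above, there are homomorphisms $\langle F_i\rangle\to\GL(n,\CC)$ that are injective on $F_i$. Following Mal'cev, take their ultraproduct along a nonprincipal ultrafilter. This embeds $G$ into $\GL(n,K)$ for a field $K$ of characteristic zero. As $G$ is countable, we may replace $K$ by $\CC$.
\end{proof}

\end{document}
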